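\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Transverse-field chaos for independent sets\\ in sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the quantum annealing Hamiltonian of the maximum independent set problem on the random graph $G(n,d/n)$. It has been predicted that, in the glass phase of a sparse random optimization problem, the ground state moves to a new cluster of solutions whenever the transverse field is changed, producing a continuum of exponentially narrow avoided crossings. We prove this for independent sets when $d$ is large and the field is at most $d^{-\gamma}$, for any $\gamma>1/2$. Ground states at two distinct fields are carried by almost disjoint sets, and every interval of fields contains a point where the spectral gap is exponentially small in $n$. Moreover, an annealer that starts from the exact ground state at an arbitrarily weak field needs exponential time to reach a maximum independent set. The proof is nonperturbative and reduces chaos in the field to chaos in the disorder.
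\end{abstract}

\noindent\textbf{MSC:} 82B44, 05C80, 81P68.\\
\textbf{Keywords:} transverse-field chaos, disorder chaos, quantum annealing, spectral gap, overlap gap property.

\section{Introduction and main results}

A disordered system is called chaotic when an arbitrarily small change of a parameter replaces its ground state by an unrelated one. Here the parameter is the transverse field, which drives quantum annealing \cite{KN,FGG01}, and the system is the maximum independent set problem on a sparse random graph. We first describe the model.

Let $G$ be a finite graph with vertex set $V$ and independence number $\alpha(G)$. For $x\subset V$, let $e(x)$ be the number of edges inside $x$. Fix a penalty $U\in(1,\infty]$ and set
\[
H_0(x)=-|x|+Ue(x),
\]
with $\infty\cdot0=0$. The minimum of $H_0$ is $-\alpha(G)$, and it is attained exactly at the maximum independent sets. Let $\Omega=\{x:H_0(x)<\infty\}$, and let $A$ be the adjacency matrix of the relation $|x\triangle y|=1$ on $\Omega$. The Hamiltonian at transverse field $\Gamma\ge0$ is the operator
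\begin{equation}
H_\Gamma=H_\Gamma^G=H_0-\Gamma A\qquad\text{on }\ell^2(\Omega).
\end{equation}
For $U<\infty$ this is the usual transverse-field Ising encoding of the problem. For $U=\infty$ it is the blockade Hamiltonian used to model Rydberg arrays \cite{Eb}. We write $E(G,\Gamma)$ for its lowest eigenvalue and $\Delta(G,\Gamma)$ for the difference between its two lowest eigenvalues. When $\Gamma>0$, the ground state is unique and positive by the Perron--Frobenius theorem. Measuring a unit vector $\psi$ returns $x$ with probability $|\psi(x)|^2$. The adiabatic algorithm lowers $\Gamma$ slowly to $0$, and its running time is governed by the smallest gap met on the way.

Our graph is $G(n,d/n)$, with $d$ large and fixed and $n\to\infty$. Put
\[
a=\frac{2\log d}{d}.
\]
By a theorem of Frieze \cite{Fr}, for every $\kappa>0$ and all large $d$, we have $|\alpha(G)-an|\le\kappa an$ with high probability, that is, with probability tending to one. The nearly maximum independent sets form clusters that lie far apart \cite{CE,GS}. The question is how the clusters compete for the ground state as $\Gamma$ varies.

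Amin and Choi \cite{AC} observed that crossings between distant minima at weak field can produce very small gaps. Altshuler, Krovi and Roland \cite{AKR} argued by perturbation theory that such crossings are typical for random instances of NP-complete problems. Knysh and Smelyanskiy \cite{KS} objected that the argument breaks down once the degeneracy of the classical levels and the statistics of extremes are taken into account. Foini, Semerjian and Zamponi \cite{FSZ} analyzed a toy model made of independent random subcubes and found a continuum of level crossings in its glass phase. They raised the problem of extending this picture to realistic optimization problems, where it is expected to hold \cite{BFKSZ,BSZ}. Knysh \cite{Kn} discussed the phenomenon under the name \emph{transverse-field chaos} and exhibited it in a Hopfield model with two patterns.

Exponentially small gaps have been derived for specially designed instances (see, e.g., \cite{Re,Ch}) and proved for the quantum random energy model \cite{AW}. For independent sets in $G(n,d/n)$, the overlap gap property is known to obstruct the quantum approximate optimization algorithm up to a depth of order $\log n$ \cite{FGG20}. We are not aware of a proof of the predicted crossings for any sparse random ensemble.

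We establish them for independent sets. In the three theorems below, $U\in(1,\infty]$ and $\gamma>1/2$ are fixed, $G=G(n,d/n)$, and
\[
\Gamma_*=d^{-\gamma}.
\]

\begin{theorem}\label{T1}
Let $\kappa>0$ and $d\ge d_0(U,\gamma,\kappa)$. For any $0\le\Gamma_1<\Gamma_2\le\Gamma_*$ there is $c>0$ such that $G$ has the following property with high probability. If $x^1$ and $x^2$ are obtained by measuring ground states of $H_{\Gamma_1}$ and $H_{\Gamma_2}$, then with probability at least $1-e^{-cn}$,
\[
|x^1|,\,|x^2|\ge(1-\kappa)an\qquad\text{and}\qquad|x^1\cap x^2|\le\kappa an .
\]
\end{theorem}

\begin{theorem}\label{T2}
Let $d\ge d_0(U,\gamma)$. There is $c>0$ such that for every fixed $0<\Gamma_1<\Gamma_2\le\Gamma_*$, with high probability,
\[
\min_{\Gamma_1\le\Gamma\le\Gamma_2}\Delta(G,\Gamma)\le e^{-cn}.
\]
\end{theorem}

The constant $c$ in Theorem \ref{T2} does not depend on the interval. So the fields with a gap below $e^{-cn}$ become dense in $[0,\Gamma_*]$. The intervals stay away from $\Gamma=0$, so the degeneracy of $H_0$ is not the cause. The third theorem shows that the crossings obstruct the dynamics, even if all earlier bottlenecks have been passed at no cost.

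\begin{theorem}\label{T3}
Let $d\ge d_0(U,\gamma)$. There is $c>0$ such that for every $\Gamma_2\in(0,\Gamma_*]$ there are $\eta,C>0$ for which $G$ has the following property with high probability. Let $T\le e^{cn}$, and let $\Gamma:[0,T]\to[0,\Gamma_*]$ be any Lipschitz function with $\Gamma(0)=\Gamma_2$ and total variation at most $2\Gamma_*$. Let $i\psi'(t)=H_{\Gamma(t)}\psi(t)$, where $\psi(0)$ is the ground state of $H_{\Gamma_2}$. If $x$ is obtained by measuring $\psi(T)$, then with probability at least $1-C/n$,
\[
H_0(x)\ge-\alpha(G)+\eta n .
\]
\end{theorem}

The schedule may depend on $G$, and it may pause or reverse. The exponent $1/2$ is the natural limit of the weak-field regime. Indeed, for finite $U$ and $\Gamma=d^{-\gamma}$ with $\gamma<1/2$, a product state of density $1/d$ has energy about $-2\Gamma n/\sqrt d$, which is far below $-\alpha(G)$.

The proof rests on two facts. First, for any $\Gamma_1<\Gamma_2$ there is a finite forest which, when attached to a vertex, has almost no effect at the field $\Gamma_1$ but acts as a deletion of that vertex at the field $\Gamma_2$. The random graph contains a positive density of these forests. Hence changing the field amounts to changing the disorder. Second, the model is chaotic under the deletion of $\varepsilon n$ random vertices, and keeping the same cluster costs an energy that is linear in $\varepsilon n$.

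Disorder chaos was proved for the Sherrington--Kirkpatrick model by Chatterjee \cite{Cha} and, with an external field, by Chen \cite{Chen}. As in \cite{Chen}, we express chaos as an extensive cost for two coupled systems to have a forbidden overlap. Our bound on this cost uses the overlap gap property of Gamarnik and Sudan \cite{GS} in the ensemble form of \cite{CGPR}. It also uses a positivity inequality along a reversible resampling chain, an idea used by Huang and Sellke \cite{HS} for low-degree algorithms. The passage from a planted graph to $G(n,d/n)$ is a variant of the planting method of \cite{ACO}.

The forests are large and rare, so our results are asymptotic and give no information at practical sizes. For the same reason the proof does not cover random regular graphs. We make no claim about the gap at a single field fixed in advance.

Section \ref{S2} states the main estimate, Proposition \ref{P1}, and derives it from the two facts above. Section \ref{S3} collects the geometric and spectral preliminaries. The two facts are proved in Sections \ref{S4} and \ref{S5}, and the theorems in Section \ref{S6}.

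\section{Methodology}\label{S2}

Throughout, we fix $\zeta$ with $0<\zeta\le1/100$ and $10\zeta<\gamma-1/2$, and we set
\[
p=\frac dn,\qquad u=\min(U,2),\qquad\delta=\frac{(u-1)\zeta}{8}.
\]
We take $d$ large in terms of $U,\gamma,\zeta$, and $n$ large in terms of all the fixed quantities. Distances between subsets of vertices are Hamming distances.

We extend vectors on $\Omega$ by zero to all subsets of $V$. For a unit vector $\psi$ we write $\la O\ra=\la\psi,O\psi\ra$. Let $x_v$ be the indicator of $v\in x$ and let $X_v$ be the operator that flips it. Then $\la A\ra=\sum_v\la X_v\ra$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{kin}
|\la X_v\ra|\le2\la x_v\ra^{1/2},\qquad|\la A\ra|\le2\bigl(|V|\,\la|x|\ra\bigr)^{1/2}.
\end{equation}
For a family $\cA$ of subsets of $V$, let $E(G,\Gamma;\cA)$ be the infimum of $\la H_\Gamma\ra$ over unit vectors supported in $\cA\cap\Omega$. The excess energy of $\cA$ is
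\[
\ex(G,\Gamma;\cA)=E(G,\Gamma;\cA)-E(G,\Gamma).
\]
For $V'\subset V$ let $\cA|_{V'}=\{x\cap V':x\in\cA\}$. If $\psi$ is supported in $\cA\cap\Omega$, then decomposing it according to $x\setminus V'$ shows that
\begin{equation}\label{res}
\la H_\Gamma^{G[V']}\ra\ge E\bigl(G[V'],\Gamma;\cA|_{V'}\bigr).
\end{equation}
The penalty terms are nonnegative. So for $W\subset V$, with averages taken in a ground state of $G$,
\begin{equation}\label{del}
E(G-W,\Gamma)\le E(G,\Gamma)+\sum_{v\in W}\bigl(\la x_v\ra+\Gamma\la X_v\ra\bigr).
\end{equation}

A set $S$ is \emph{large} in a graph if it is independent and $(1-\delta)an\le|S|\le an$. Two sets are \emph{close} if $|S\cap S'|>(1-\zeta)an$, and \emph{far} if $|S\cap S'|<\zeta an$. These notions refer to $n$ even when the graph has fewer vertices. We need the following form of the overlap gap property, whose first moment proof is given in Section \ref{S3}.

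\begin{lemma}\label{L1}
There is $c_1\in(0,a/4]$ with the following property. Let $m\le n$ and $W\subset[m]$. Let $G,G'$ be copies of $G(m,p)$ that agree on the pairs inside $W$ and are independent elsewhere. Then, with probability at least $1-e^{-c_1n}$:
\begin{enumerate}
\item[(a)] $\alpha(G)\le an$;
\item[(b)] if $S$ is large in $G$ and $S'$ is large in $G'$, then $S$ and $S'$ are close or far;
\item[(c)] if $|W|\le an/4$, then all such $S$ and $S'$ are far.
\end{enumerate}
\end{lemma}

We call a graph \emph{clustered} if it satisfies (a) and (b) with $G'=G$. Its induced subgraphs are then clustered as well. For sets of size at most $an$,
\begin{equation}\label{trans}
\text{if $S$ is close to $S'$ and $S'$ is close to $S''$, then $S$ is not far from $S''$.}
\end{equation}
So in a clustered graph, closeness is an equivalence relation on the large sets.

Now let $G=G(n,p)$. Let $\cT$ be the event that $G$ is clustered, has at most $dn$ edges, and satisfies $\alpha(G)\ge(1-\delta/8)an$. By Lemma \ref{L1} and Frieze's theorem, $\PP(\cT)\to1$. On $\cT$, let $\cL$ be the family of independent sets of size at least $(1-\delta/2)an$. Its closeness classes are the \emph{clusters}. For a cluster $C$ and $j=2,3$, put
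\[
C^{(j)}=\{x\in\Omega:\dist(x,C)\le j\zeta an\}.
\]
Each cluster has diameter at most $2\zeta an$. For distinct clusters, the sets $C^{(3)}$ are at distance at least $an$ from each other. We say that $C$ is \emph{$\eta$-optimal at $\Gamma$} if $\ex(G,\Gamma;C^{(3)})\le\eta n$. All three theorems follow from the next estimate.

\begin{proposition}\label{P1}
For any $0\le\Gamma_1<\Gamma_2\le\Gamma_*$ there is $\eta>0$ such that, with high probability, $\cT$ holds and no cluster is $\eta$-optimal at both $\Gamma_1$ and $\Gamma_2$.
\end{proposition}

The first ingredient is disorder chaos. For a set $S$ of vertices of a graph $G_0$, let
\[
\mathcal B(S)=\{x:|x\triangle S|\le5\zeta an\}.
\]
We say that $S$ is \emph{$h$-good for $(G_0,\Gamma)$} if $S$ is large in $G_0$ and $\ex(G_0,\Gamma;\mathcal B(S))\le h$.

\begin{proposition}\label{P2}
There is $c_0>0$, depending only on $U,\gamma,\zeta,d$, with the following property. Fix $0<\varepsilon\le1/4$ and let $K=\lfloor\varepsilon n\rfloor$. Let $3n/4\le m\le n$ and $\Gamma_1,\Gamma_2\in[0,\Gamma_*]$. Let $G_0=G(m,p)$, and let $D$ be an independent uniform set of $K$ of its vertices. Let $\mathcal E$ be the event that some $c_0K$-good set for $(G_0,\Gamma_1)$ is close to some $c_0K$-good set for $(G_0-D,\Gamma_2)$. Then $\PP(\mathcal E)\le e^{-c_0K}$ for large $n$.
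\end{proposition}

It is essential that $c_0$ does not depend on $\varepsilon$. The second ingredient concerns finite trees. For a tree $B$ with root $r$, let
\[
\varphi_B(\Gamma)=\min\operatorname{spec}\bigl(H^B_\Gamma+Ux_r\bigr)-E(B,\Gamma).
\]
For $U=\infty$, the first term is understood as the lowest energy with $r$ forced to be empty. Thus $\varphi_B$ is the price that the tree pays when a neighbor of its root is occupied. By \eqref{del}, $0\le\varphi_B(\Gamma)\le1+\Gamma$. By the Perron--Frobenius theorem, $\varphi_B(\Gamma)>0$ when $\Gamma>0$.

\begin{proposition}\label{P3}
For any $0\le\Gamma_1<\Gamma_2$, the infimum of $\varphi_B(\Gamma_1)/\varphi_B(\Gamma_2)$ over all finite rooted trees $B$ is zero.
\end{proposition}

To \emph{attach} a rooted forest $F$ at a vertex $v$ means to add a new copy of $F$ and join all its roots to $v$. Proposition \ref{P3} turns a change of field into a deletion of vertices, in the following sense.

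\begin{lemma}\label{L2}
Let $0\le\Gamma_1<\Gamma_2\le1$ and $\theta>0$. There is a finite rooted forest $F$ with the following property. Let $G_0$ be any graph, with vertex set $V_0$, and let $D\subset V_0$. Let $G$ be obtained by attaching $F$ at each vertex of $D$. Then, for every $\cA$,
\begin{align}
\ex\bigl(G_0,\Gamma_1;\cA|_{V_0}\bigr)&\le\ex(G,\Gamma_1;\cA)+\theta|D|,\label{neutral}\\
\ex\bigl(G_0-D,\Gamma_2;\cA|_{V_0\setminus D}\bigr)&\le\ex(G,\Gamma_2;\cA)+\theta|D|.\label{kill}
\end{align}
\end{lemma}

\begin{proof}
Choose $B$ with $(3+1/\theta)\varphi_B(\Gamma_1)\le\theta\varphi_B(\Gamma_2)$. Let $F$ consist of $M=\lceil(1+1/\theta)/\varphi_B(\Gamma_2)\rceil$ copies of $B$. Since $\varphi_B(\Gamma_2)\le2$, we have
\[
M\varphi_B(\Gamma_1)\le\theta,\qquad M\varphi_B(\Gamma_2)\ge1+1/\theta .
\]

Consider first $\Gamma_1$. Take as a trial state the product of a ground state of $G_0$ and a ground state of $H^B_{\Gamma_1}+Ux_r$ on each tree. Since $x_vx_r\le x_r$, this gives
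\[
E(G,\Gamma_1)\le E(G_0,\Gamma_1)+|D|\bigl(ME(B,\Gamma_1)+\theta\bigr).
\]
Dropping the edges between $D$ and the roots and using \eqref{res}, we also have
\[
E(G,\Gamma_1;\cA)\ge E(G_0,\Gamma_1;\cA|_{V_0})+|D|ME(B,\Gamma_1).
\]
These two bounds imply \eqref{neutral}.

At $\Gamma_2$, a product state with $D$ empty gives $E(G,\Gamma_2)\le E(G_0-D,\Gamma_2)+|D|ME(B,\Gamma_2)$. For the lower bound, drop the edges of $G_0$ that meet $D$. The terms of the forest at $v\in D$, including its edges to $v$, commute with $x_v$. In any state they therefore contribute at least $ME(B,\Gamma_2)+M\varphi_B(\Gamma_2)\la x_v\ra$. The vertex $v$ itself contributes $-\la x_v\ra-\Gamma_2\la X_v\ra$. By \eqref{kin},
\[
\bigl(M\varphi_B(\Gamma_2)-1\bigr)\la x_v\ra-\Gamma_2\la X_v\ra\ge\theta^{-1}\la x_v\ra-2\la x_v\ra^{1/2}\ge-\theta .
\]
Applying \eqref{res} to the remaining terms gives \eqref{kill}.
\end{proof}

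\begin{proof}[Proof of Proposition \ref{P1}]
Take $c_0$ from Proposition \ref{P2}, and take $F$ from Lemma \ref{L2} with $\theta=c_0/2$. Let $f$ be the number of vertices of $F$, and put $\lambda=d^fe^{-df}$. Let $K=\lfloor\varepsilon n\rfloor$ and $\eta=c_0\varepsilon/4$, where $\varepsilon>0$ will be small in terms of $F$ and $c_0$.

A \emph{$K$-marking} consists of an injection of the vertices of $K$ labeled copies of $F$ into $[n]$, together with distinct vertices $v_1,\dots,v_K$ outside its image. Let $V_0$ be the complement of the image and let $D=\{v_1,\dots,v_K\}$. The marking is \emph{valid} if $G$ is exactly $G[V_0]$ with the $i$th copy attached at $v_i$ for every $i$. Let $X$ be the number of valid $K$-markings.

There are at most $n^{(f+1)K}$ markings. Validity requires $fK$ given edges to be present and at least $fK(n-fK-1)$ given edges to be absent. For small $\varepsilon$, it follows that
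\begin{equation}\label{EX}
\EE X\le(\lambda n)^K\exp\bigl(dfK(fK+1)/n\bigr)\le(\lambda n)^Ke^{c_0K/4}.
\end{equation}

Next we bound $X$ from below. Choose $\ell$ with $\PP(\mathrm{Poisson}(d)\le\ell)>e^{-c_0/8}$. Let $Y$ be the number of valid $1$-markings in which $v_1$ has at most $\ell$ neighbors in $V_0$. Then
\[
\EE Y/n\to\lambda\,\PP(\mathrm{Poisson}(d)\le\ell).
\]
Each marking counted by $Y$ embeds a tree on $f+1$ vertices into the set of vertices of degree at most $\ell+f$. So, in any graph, a vertex belongs to at most $b=(f+1)(\ell+f)^f$ such markings. Changing one edge thus changes $Y$ by at most $2b$, and the Efron--Stein inequality gives $\operatorname{Var}Y=O(n)$. Hence $Y\ge\lambda ne^{-c_0/8}$ with high probability. Any sequence of $K$ vertex-disjoint markings counted by $Y$ forms a valid $K$-marking. For small $\varepsilon$ we conclude that, with high probability,
\begin{equation}\label{Xlow}
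X\ge\bigl(Y-(f+1)bK\bigr)^K\ge(\lambda n)^Ke^{-c_0K/4}.
\end{equation}

Let $\mathcal F$ be the event that $\cT$ holds and some cluster $C$ is $\eta$-optimal at both fields. Suppose that $\mathcal F$ occurs, fix $S\in C$, and consider any valid $K$-marking. If $(f+1)\varepsilon\le\delta a/2$, the sets $S_1=S\cap V_0$ and $S_2=S_1\setminus D$ are large and close. Moreover,
\[
C^{(3)}|_{V_0}\subset\mathcal B(S_1),\qquad C^{(3)}|_{V_0\setminus D}\subset\mathcal B(S_2),\qquad\eta n+\theta K\le c_0K .
\]
By Lemma \ref{L2}, the event $\mathcal E$ of Proposition \ref{P2} then holds for the pair $(G[V_0],D)$.

The validity of a marking is independent of $G[V_0]$, and its probability is the same for all markings. For a fixed injection, summing over $v_1,\dots,v_K$ amounts to choosing $D$ uniformly. Proposition \ref{P2}, with $m=n-fK$, therefore gives
\[
\EE[X1_{\mathcal F}]\le e^{-c_0K}\,\EE X .
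\]
Together with \eqref{EX} and \eqref{Xlow}, this yields $\PP(\mathcal F)\le o(1)+e^{-c_0K/2}$.
\end{proof}

\section{Preliminary results}\label{S3}

\begin{proof}[Proof of Lemma \ref{L1}]
Let $k=\lfloor an\rfloor+1$. The expected number of independent sets of size $k$ is at most
\[
\Bigl(\frac ea\,e^{-p(k-1)/2}\Bigr)^k=\Bigl(\frac{e+o(1)}{2\log d}\Bigr)^k\le e^{-an},
\]
which proves (a).

Now consider pairs with $|S|=s_1an$, $|S'|=s_2an$ and $|S\cap S'|=ran$, where $s_1,s_2\in[1-\delta,1]$. Their union has size $j=(s_1+s_2-r)an\ge an/2$. So the number of such pairs is at most $\binom nj3^j\le(6e/a)^j\le d^j$. For both sets to be independent, we need
\[
\binom{|S|}2+\binom{|S'|}2-\binom{|S\cap S'\cap W|}2
\]
independent Bernoulli$(p)$ variables to vanish. Put $r'=\min(r,|W|/an)$. Since $p(an)^2/2=an\log d$ and $pan=2\log d$, the expected number of pairs is at most
\[
d^2\exp\bigl[an\log d\,(s_1-s_1^2+s_2-s_2^2-r+r'^2)\bigr]\le d^2\exp\bigl[an\log d\,(2\delta-r+r'^2)\bigr].
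\]
We have $2\delta-r+r'^2\le-\zeta/2$ if $\zeta\le r\le1-\zeta$. The same bound holds if $r>1-\zeta$ and $r'\le1/4$. Summing over the at most $(n+1)^3$ choices of the three sizes gives (b) and (c).
\end{proof}

From now on we write
\[
w=\frac{\delta an}{100},\qquad e_0=(1-\delta/8)an .
\]

\begin{lemma}\label{L3}
Let $G$ have at most $2n$ vertices, let $\Gamma\le\Gamma_*$, and let $\psi$ be a unit vector.
\begin{enumerate}
\item[(a)] If $\alpha(G)\le2an$ and $\la H_\Gamma\ra\le0$, then $\la|x|\ra\le10an/(u-1)$.
\item[(b)] If $\la|x|\ra\le10an/(u-1)$, then $\Gamma_*|\la A\ra|\le w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\Gamma_*^2/a\to0$ as $d\to\infty$. Part (b) then follows from \eqref{kin}. For (a), removing one endpoint of each edge in $x$ shows that $e(x)\ge|x|-\alpha(G)$. Hence $H_0(x)\ge(u-1)|x|-4an$. By \eqref{kin},
\[
\Gamma\la A\ra\le\frac{u-1}2\la|x|\ra+\frac{4\Gamma^2n}{u-1}\le\frac{u-1}2\la|x|\ra+an .
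\]
Thus $0\ge\la H_\Gamma\ra\ge\frac{u-1}{2}\la|x|\ra-5an$.
\end{proof}

On the event $\cT$, let $\cN(s)=\{x\in\Omega:\dist(x,\cL)>s\}$. The next lemma says that the clusters are separated by an extensive energy barrier.

\begin{lemma}\label{L4}
On $\cT$, for all $\Gamma\le\Gamma_*$,
\[
E(G,\Gamma)\le-e_0\qquad\text{and}\qquad E\bigl(G,\Gamma;\cN(\zeta an)\bigr)\ge-e_0+36w .
\]
\end{lemma}

\begin{proof}
The first bound holds because $E(G,\Gamma)\le-\alpha(G)$. Suppose that $H_0(x)\le-(1-\delta/2)an$. Removing one endpoint of each edge in $x$ leaves an independent set $S$ with
\[
an\ge|S|\ge|x|-e(x)\ge(1-\delta/2)an+(u-1)e(x).
\]
So $S\in\cL$ and $|x\triangle S|\le e(x)\le\zeta an$. Consequently $H_0>-(1-\delta/2)an=-e_0+37.5w$ on $\cN(\zeta an)$. By Lemma \ref{L3}, the transverse term lowers the energy of a state with $\la H_\Gamma\ra\le0$ by at most $w$.
\end{proof}

We now localize the ground state by a discrete estimate of Agmon type \cite{Ag}. Let $\cU(\Gamma,\eta)$ be the union of the sets $C^{(2)}$ over all clusters $C$ that are $\eta$-optimal at $\Gamma$.

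\begin{lemma}\label{L5}
There is $c_2>0$, and for each $\eta>0$ there is $c(\eta)>0$, such that on $\cT$ every ground state $\psi$ at every $\Gamma\le\Gamma_*$ satisfies
\[
\|1_{\cN(2\zeta an)}\psi\|\le e^{-c_2n},\qquad\|1_{\cU(\Gamma,\eta)^c}\,\psi\|\le e^{-c(\eta)n}.
\]
\end{lemma}

\begin{proof}
For $\cA\subset\Omega$, let $\cA_j$ be its $j$-neighborhood in $\Omega$. Put $\psi_j=1_{\cA_j}\psi$, $m_j=\|\psi_j\|^2$ and $k=\lfloor\zeta an\rfloor$. Suppose that $\ex(G,\Gamma;\cA_k)\ge\eta n$. For $j\le k$, the eigenvalue equation and the bound $\Gamma\|A\|\le n$ give
\[
\eta n\,m_j\le\bigl\la\psi_j,(H_\Gamma-E(G,\Gamma))\psi_j\bigr\ra=\Gamma\la\psi_j,A(\psi_{j+1}-\psi_j)\ra\le n\sqrt{m_j(m_{j+1}-m_j)} .
\]
So $m_{j+1}\ge(1+\eta^2)m_j$, and hence $\|1_{\cA}\psi\|^2\le(1+\eta^2)^{-\zeta an}$.

For the first claim, apply this to $\cA=\cN(2\zeta an)$ with $\eta=36w/n$, using Lemma \ref{L4}. For the second, apply it also to the union of the sets $C^{(2)}$ over the clusters that are not $\eta$-optimal. The hypothesis holds because $A$ has no entries between distinct sets $C^{(3)}$.
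\end{proof}

\section{Proof of Proposition \ref{P2}}\label{S4}

We first show that there are few nearly optimal clusters. If there were many, one of them could absorb far more newly added vertices than the density of a ground state allows.

\begin{lemma}\label{L6}
There are $C_1,\eta_0>0$, depending only on $U,\gamma,\zeta,d$, with the following property. Let $n/2\le m\le n$, $\Gamma\le\Gamma_*$, $\sqrt n\le h\le\eta_0n$ and $G=G(m,p)$. Let $\mathcal M$ be the event that $\alpha(G)\le an$ and there are at least $e^{C_1h}$ pairwise far $h$-good sets for $(G,\Gamma)$. Then $\PP(\mathcal M)\le2e^{-2h}$.
\end{lemma}

\begin{proof}
Put
\[
\beta=\frac{d^{-10\zeta}}4,\qquad q=\frac{\beta^2d^{-3\zeta}}{32},\qquad L=\Bigl\lceil\frac{1024\,h}{(\beta q)^2}\Bigr\rceil .
\]
Choose $C_1$ so that $e^{C_1h}\ge d^{3L+4}$, and $\eta_0$ so that $L\le qn/(8d)$. Add a set $W$ of $L$ new vertices to $G$, to obtain $G^+=G(m+L,p)$. For $i\in W$, let $N_i$ be the set of old neighbors of $i$. We will show that for every $G\in\mathcal M$, with conditional probability at least $1/2$,
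\begin{equation}\label{gain}
E(G^+,\Gamma)\le E(G,\Gamma)-\beta qL/8 .
\end{equation}

Fix $G\in\mathcal M$ and a family of pairwise far $h$-good sets as in the statement. For $S$ in this family, let $\psi_S\ge0$ be a unit minimizer of the energy on $\mathcal B(S)$, and write $\la\cdot\ra_S$ for its averages. For a set $N$ of old vertices, define
\[
y_S(N)=1_{\{N\cap S=\emptyset\}}\Bigl(\la1_{\{x\cap N=\emptyset\}}\ra_S-\Gamma\sum_{v\in N}\la X_v\ra_S\Bigr).
\]
Call $N$ \emph{useful} for $S$ if $y_S(N)\ge\beta$. Let $N$ contain each old vertex independently with probability $p$. On $\mathcal B(S)$ we have $|x\setminus S|\le5\zeta an$ and $|x|\le2an$. So \eqref{kin} gives
\[
\EE\bigl[y_S(N)\mid N\cap S=\emptyset\bigr]\ge(1-p)^{5\zeta an}-2\Gamma_*d\sqrt{2a}\ge3\beta-\beta .
\]
Here we used $(1-p)^{5\zeta an}\to d^{-10\zeta}$ and $10\zeta<\gamma-1/2$. Since $y_S\le1$, it follows that
\[
\PP(N\text{ is useful for }S)\ge\beta(1-p)^{an}\ge\beta d^{-2}/2 .
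\]
For two distinct members $S,S'$ of the family,
\[
\PP(N\text{ is useful for both})\le(1-p)^{|S\cup S'|}\le d^{-4+3\zeta}.
\]
Take any subfamily with at least $d^4$ members, and let $Z$ be the fraction of them for which $N$ is useful. Then $\EE Z\ge\beta d^{-2}/2$ and $\EE Z^2\le2d^{-4+3\zeta}$. By the Paley--Zygmund inequality,
\[
\PP(Z\ge d^{-3})\ge\PP(Z\ge\EE Z/2)\ge q .
\]

Reveal the sets $N_i$ one at a time. Call a step successful if $N_i$ is useful for a fraction at least $d^{-3}$ of the current family. In that case keep only those members; otherwise keep the whole family. The family always has at least $d^4$ members, so each step succeeds with conditional probability at least $q$. With probability at least $3/4$, there are at least $qL/2$ successes. By Markov's inequality and the bound on $L$, with probability at least $3/4$ there are at most $qL/4$ edges inside $W$. On both events, we can find a member $S$ and an independent set $I\subset W$ such that $|I|\ge qL/4$ and $N_i$ is useful for $S$ for every $i\in I$.

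Transport $\psi_S$ by the injection
\[
x\mapsto x\cup\{i\in I:N_i\cap x=\emptyset\}.
\]
This creates no edge inside the set, and it lowers $H_0$ by the number of added vertices. It leaves $\la X_v\ra$ unchanged for every old vertex $v\notin\bigcup_{i\in I}N_i$. All the other averages $\la X_v\ra$ are nonnegative in the new state. Therefore
\[
E(G^+,\Gamma)\le E(G,\Gamma)+h-\sum_{i\in I}y_S(N_i)\le E(G,\Gamma)+h-\beta qL/4,
\]
which implies \eqref{gain}.

On the other hand, by exchangeability, $(G^+,W)$ has the law of $G(m+L,p)$ together with an independent uniform set of $L$ vertices. Condition on $G^+$, and assume that $\alpha(G^+)\le2an$; this holds on $\mathcal M$. In a nonnegative ground state of $G^+$, the numbers $b_v=\la x_v\ra+\Gamma\la X_v\ra$ lie in $[0,2]$. By Lemma \ref{L3}, their mean is at most $21a/(u-1)$. This is less than $\beta q/16$, because $\beta q=d^{-33\zeta}/2048$. By \eqref{del}, the inequality \eqref{gain} forces $\sum_{v\in W}b_v\ge\beta qL/8$. Hoeffding's inequality for sampling without replacement \cite{Ho} bounds the probability of this by
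\[
\exp\bigl(-(\beta q)^2L/512\bigr)\le e^{-2h}.
\]
Hence $\PP(\mathcal M)/2\le e^{-2h}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Put $h=c_0K$, where $c_0\le\min(\eta_0,c_1/2)$ will be chosen at the end. Suppose that $\PP(\mathcal E)>e^{-h}$. We will construct a chain of graphs along which a large set moves in small steps, contradicting Lemma \ref{L1}.

We give each pair consisting of a graph and a field a random \emph{label}. Suppose that the graph is clustered and has an $h$-good set. We then choose uniformly one of the closeness classes of large sets that contain an $h$-good set, and the label is the first $h$-good set of that class in a fixed order. In all other cases the label is $\emptyset$. Let $S$ and $S'$ be the labels of $(G_0,\Gamma_1)$ and $(G_0-D,\Gamma_2)$, chosen independently given the graphs.

Apply Lemma \ref{L1} to $G_0$, and Lemma \ref{L6} to $G_0$ and to $G_0-D$. Outside an event of probability at most $e^{-c_1n}+4e^{-2h}\le e^{-h}/2$, the graph $G_0$ is clustered and each label is chosen among at most $e^{C_1h}$ classes. Since closeness is transitive in $G_0$, we obtain
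\begin{equation}\label{onestep}
\PP(S\text{ and }S'\text{ are close})\ge\tfrac12e^{-h}e^{-2C_1h}\ge e^{-2(C_1+1)h}.
\end{equation}

Let $\mathcal X=(G_0,S)$ and $\mathcal Y=(G_0-D,S')$, where the graph $G_0-D$ records its vertex set. Generate a stationary Markov chain
\[
\mathcal X_0,\mathcal Y_0,\mathcal X_1,\dots,\mathcal Y_{J-1},\mathcal X_J,\qquad J=\Bigl\lceil\frac nK\log\frac{4e^2}a\Bigr\rceil,
\]
by sampling alternately from the two conditional laws of the pair $(\mathcal X,\mathcal Y)$. Write $\mathcal X_j=(G_j,S_j)$ and $\mathcal Y_j=(G_j-D_j,S_j')$. Let $\mathcal C$ be the event that every two consecutive labels in this chain are close.

Define an operator between the corresponding $L^2$ spaces by
\[
(Pg)(\mathcal Y)=\EE\bigl[1_{\{S,S'\text{ close}\}}\,g(\mathcal X)\mid\mathcal Y\bigr].
\]
Then $\PP(\mathcal C)=\la1,(P^*P)^J1\ra$. By Jensen's inequality for the spectral measure of $P^*P$, and by \eqref{onestep},
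\begin{equation}\label{chainlow}
\PP(\mathcal C)\ge\|P1\|^{2J}\ge(\EE P1)^{2J}\ge e^{-4(C_1+1)c_0JK}.
\end{equation}

We now bound $\PP(\mathcal C)$ from above. The sets $D_j$ are independent and uniform, and $G_{j+1}$ is obtained from $G_j$ by resampling all the pairs that meet $D_j$. So, given the sets $D_i$, the pair $(G_0,G_j)$ is of the kind in Lemma \ref{L1}, with $W=W_j=[m]\setminus\bigcup_{i<j}D_i$. For $k=\lceil an/4\rceil$,
\[
\PP(|W_J|\ge k)\le\binom mk\Bigl(1-\frac Km\Bigr)^{kJ}\le\Bigl(\frac{4e}a\cdot\frac a{4e^2}\Bigr)^k\le e^{-c_1n}.
\]
Thus, with probability at least $1-(J+2)e^{-c_1n}$, we have $|W_J|\le an/4$ and the conclusions of Lemma \ref{L1} hold for all the pairs $(G_0,G_j)$ with $0\le j\le J$.

In that case $\mathcal C$ cannot occur. Indeed, on $\mathcal C$ the labels $S_j$ and $S_j'$ are large in $G_j$. By \eqref{trans}, Lemma \ref{L1}(b) and induction along the chain, they are all close to $S_0$. But $S_J$ is far from $S_0$ by Lemma \ref{L1}(c). Hence
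\begin{equation}\label{chainup}
\PP(\mathcal C)\le(J+2)e^{-c_1n}.
\end{equation}

Finally, $JK\le n(1+\log(4e^2/a))$, and $J$ stays bounded as $n\to\infty$. Choose $c_0$ so that
\[
4(C_1+1)\,c_0\bigl(1+\log(4e^2/a)\bigr)\le c_1/2 .
\]
This choice does not involve $\varepsilon$, and it makes \eqref{chainlow} and \eqref{chainup} incompatible for large $n$.
\end{proof}

\section{Proof of Proposition \ref{P3}}\label{S5}

If $\Gamma_1=0$, let $B$ be a single edge. Then $\varphi_B(0)=0<\varphi_B(\Gamma_2)$, and we are done. Assume from now on that $\Gamma_1>0$.

For a rooted tree $B$ and $\Gamma>0$, let $\rho_B(\Gamma)>0$ be the average of $x_r$ in its ground state. For the tree $\bullet$ with one vertex,
\[
E(\bullet,\Gamma)=-\frac{1+\sqrt{1+4\Gamma^2}}2,\qquad\rho_\bullet(\Gamma)=\frac12+\frac1{2\sqrt{1+4\Gamma^2}} .
\]
In particular, $\rho_\bullet$ is strictly decreasing. Let $B_L$ be the tree obtained by joining a new root $o$ to the roots $r_1,\dots,r_L$ of $L$ copies of $B$. For large $L$, the vertex $o$ is occupied only virtually, and we can compute how often.

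\begin{lemma}\label{L7}
Let $U<\infty$, and fix $B$ and $\Gamma>0$. As $L\to\infty$,
\[
\rho_{B_L}(\Gamma)\sim\Bigl(\frac{\Gamma}{LU\rho_B(\Gamma)}\Bigr)^2,\qquad\varphi_{B_L}(\Gamma)\sim U\rho_{B_L}(\Gamma).
\]
\end{lemma}

\begin{proof}
We omit $\Gamma$ from the notation where possible. For $0\le t\le U$, consider the operator $H^{B_L}+tx_o$. All the estimates below are uniform in $t$. The diagonal blocks for $x_o=0$ and $x_o=1$ are
\[
M_0=\sum_{i=1}^LH^{B,i},\qquad M_1=M_0+U\sum_{i=1}^Lx_{r_i}-1+t,
\]
where $H^{B,i}$ acts on the $i$th copy. The ground state $\Psi$ of $M_0$ is a product state with energy $LE(B)$, and the spectral gap of $M_0$ is $\Delta(B)>0$. Also, $M_1\ge LE(B)+L\varphi_B-1$.

Let $(\psi_0,\psi_1)$ be the positive unit ground state of the full operator, and let $\mu\le LE(B)$ be its energy. Then
\[
(M_0-\mu)\psi_0=\Gamma\psi_1,\qquad(M_1-\mu)\psi_1=\Gamma\psi_0 .
\]
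Since $\|(M_1-\mu)^{-1}\|=O(1/L)$, the second equation gives $\|\psi_1\|=O(1/L)$. Projecting the first equation on $\Psi^\perp$ and on $\Psi$ then gives
\[
\|\psi_0-\Psi\|=O(1/L),\qquad LE(B)-\mu=O(1/L).
\]
In the state $\Psi$, the variables $x_{r_i}$ are independent with mean $\rho_B$. So
\[
\|(M_1-\mu)\Psi-LU\rho_B\Psi\|=O(\sqrt L).
\]
Applying $(M_1-\mu)^{-1}$, we find that
\[
\psi_1=\Gamma(M_1-\mu)^{-1}\psi_0=\frac{\Gamma}{LU\rho_B}\Psi+O(L^{-3/2})
\]
in norm. The case $t=0$ gives the first claim. Since $d\mu/dt=\|\psi_1\|^2$, integration over $t\in[0,U]$ gives the second.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
Suppose first that $U<\infty$. Put $g=\log(\Gamma_2/\Gamma_1)>0$ and
\[
R(B)=\log\frac{\rho_B(\Gamma_2)}{\rho_B(\Gamma_1)}-\frac{2g}3 .
\]
By Lemma \ref{L7}, as $L\to\infty$,
\[
R(B_L)\to-2R(B),\qquad\log\frac{\varphi_{B_L}(\Gamma_2)}{\varphi_{B_L}(\Gamma_1)}\to-2R(B)+\frac{2g}3 .
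\]
By induction on $k$, there are trees whose value of $R$ is arbitrarily close to $(-2)^kR(\bullet)$. Since $R(\bullet)<0$, the function $R$ is unbounded from below. The second limit now proves the claim.

Suppose next that $U=\infty$. Here we take the star $\bullet_L$, and we write $\varphi=\varphi_{\bullet_L}(\Gamma)\in(0,1+\Gamma]$. The block $x_o=0$ is again $M_0$, and its spectral gap is at least $1$. The block $x_o=1$ consists of a single state of energy $-1$, which is coupled only to the basis vector $e_\emptyset$ of the first block. The ground energy is $\mu=LE(\bullet,\Gamma)-\varphi$. Eliminating $\psi_0$ from the eigenvalue equation gives
\[
-1-\mu=\Gamma^2\bigl\la e_\emptyset,(M_0-\mu)^{-1}e_\emptyset\bigr\ra=\Gamma^2\Bigl(\frac{(1-\rho_\bullet(\Gamma))^L}{\varphi}+O(1)\Bigr).
\]
Hence
\[
\varphi_{\bullet_L}(\Gamma)\sim\frac{\Gamma^2(1-\rho_\bullet(\Gamma))^L}{L\,|E(\bullet,\Gamma)|}.
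\]
Since $1-\rho_\bullet$ is strictly increasing, $\varphi_{\bullet_L}(\Gamma_1)/\varphi_{\bullet_L}(\Gamma_2)\to0$.
\end{proof}

\section{Proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}}\label{S6}

In this section, $\eta$ is given by Proposition \ref{P1} for the two fields under consideration, and we work on the event of that proposition.

\begin{proof}[Proof of Theorem \ref{T1}]
Choose $\zeta\le\kappa/5$. By Lemma \ref{L5}, outside an event of exponentially small probability, $x^1\in\cU(\Gamma_1,\eta)$ and $x^2\in\cU(\Gamma_2,\eta)$. So each $x^j$ is within distance $2\zeta an$ of some $S^j\in\cL$. By Proposition \ref{P1}, the sets $S^1$ and $S^2$ belong to different clusters, and so they are far. Thus $|x^j|\ge(1-3\zeta)an$ and $|x^1\cap x^2|\le5\zeta an$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\cU=\cU(\Gamma_2,\eta)$, and let $\psi_\Gamma$ be the positive ground state, which is continuous in $\Gamma>0$. By Proposition \ref{P1} and Lemma \ref{L5}, the mass $\|1_{\cU}\psi_\Gamma\|^2$ is $o(1)$ at $\Gamma_1$ and $1-o(1)$ at $\Gamma_2$. So it equals $1/2$ at some $\Gamma\in(\Gamma_1,\Gamma_2)$. At this field, $\phi=(1_{\cU}-1_{\cU^c})\psi_\Gamma$ is a unit vector orthogonal to $\psi_\Gamma$. Every point outside $\cU$ that is adjacent to $\cU$ lies in $\cN(2\zeta an)$. Therefore, by Lemma \ref{L5},
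\[
\Delta(G,\Gamma)\le\la\phi,H_\Gamma\phi\ra-E(G,\Gamma)=4\Gamma\la1_{\cU}\psi_\Gamma,A1_{\cU^c}\psi_\Gamma\ra\le4ne^{-c_2n}.
\]
The constant $c_2$ does not depend on $\Gamma_1$ or $\Gamma_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Take $\Gamma_1=0$. Let $\cV$ be the union of the sets $C^{(3)}$ over the clusters that are $\eta$-optimal at $\Gamma_2$. None of these clusters is $\eta$-optimal at $0$, so $H_0>-\alpha(G)+\eta n$ on $\cV$. It is therefore enough to show that $\|1_{\cV}\psi(T)\|^2\ge1-C/n$. We do this with an observable supported on $\cV$ whose average is almost nondecreasing in time.

Let $\widetilde H_\Gamma$ and $\widetilde A$ be the compressions of $H_\Gamma$ and $A$ to $\ell^2(\cV)$. The sets in $\cV$ have size at most $2an$, so $\Gamma_*\|\widetilde A\|\le w$ by Lemma \ref{L3}(b). Fix a smooth function $g$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$, with $g'=-k^2$ for some real $k\in C_c^\infty(\mathbb R)$. Define
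\[
\Lambda(t)=\frac1w\Bigl(\widetilde H_{\Gamma(t)}+e_0-w-\|\widetilde A\|\int_0^t|\Gamma'(s)|\,ds\Bigr),\qquad Q(t)=g(\Lambda(t)),
\]
and extend $Q(t)$ by zero to $\ell^2(\Omega)$. Then $0\le Q(t)\le1_{\cV}$ and $\Lambda'(t)\le0$. The function $q(t)=\la\psi(t),Q(t)\psi(t)\ra$ satisfies, for almost every $t$,
\begin{equation}\label{qprime}
q'(t)\ge-\|[H_{\Gamma(t)},Q(t)]\|+\la\psi(t),Q'(t)\psi(t)\ra .
\end{equation}

\emph{The initial value.} By Lemma \ref{L5}, the norm $\|1_{\cV^c}\psi(0)\|$ is exponentially small. Hence so is the norm of
\[
\bigl(\widetilde H_{\Gamma_2}-E(G,\Gamma_2)\bigr)1_{\cV}\psi(0)=\Gamma_21_{\cV}A1_{\cV^c}\psi(0).
\]
The operator $Q(0)$ is the identity on the spectral subspace $\{\widetilde H_{\Gamma_2}\le-e_0+w\}$, and $E(G,\Gamma_2)\le-e_0$. So $1-q(0)$ is exponentially small.

\emph{The commutator.} Fix $t$ and write $\Gamma=\Gamma(t)$. By the bound on the total variation, the range of $Q(t)$ lies in the range of the spectral projection $\Pi$ of $\widetilde H_\Gamma$ on $(-\infty,-e_0+4w]$. Let $M$ be the restriction of $\widetilde H_\Gamma$ to the range of $\Pi$. For $j\ge0$, let $\mathcal O_j=\cV\cap\cN(\zeta an+j)$, let $H_j$ be the compression of $H_\Gamma$ to $\mathcal O_j$, and let $Y_j=1_{\mathcal O_j}\Pi$. For $j\ge1$,
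\[
H_jY_j-Y_jM=R_j,\qquad R_j:=\Gamma\,1_{\mathcal O_j}\widetilde A\,1_{\mathcal O_{j-1}\setminus\mathcal O_j}\Pi,\qquad\|R_j\|\le w\|Y_{j-1}\| .
\]
By Lemma \ref{L4}, $H_j\ge-e_0+36w$. Hence $Y_j=\int_0^\infty e^{-sH_j}R_je^{sM}\,ds$, and so $\|Y_j\|\le\|Y_{j-1}\|/32$. Every point of $\cV$ with a neighbor outside $\cV$ lies in $\mathcal O_{\lceil\zeta an\rceil}$. Since $Q(t)$ commutes with $\widetilde H_\Gamma$, it follows that
\begin{equation}\label{comm}
\|[H_\Gamma,Q(t)]\|\le2\|1_{\cV^c}A\,Q(t)\|\le2n\,2^{-\zeta an}.
\end{equation}

\emph{The time derivative.} Write $g'(y)=\int\xi(s)e^{isy}\,ds$, where $\xi$ is a Schwartz function. Duhamel's formula gives
\[
Q'=\int\xi(s)\int_0^1e^{irs\Lambda}\,\Lambda'\,e^{i(1-r)s\Lambda}\,dr\,ds .
\]
We use the bound $\|[e^{is\Lambda},\Lambda']\|\le|s|\,\|[\Lambda,\Lambda']\|$ in this formula and in the Fourier representation of $k(\Lambda)$. This gives
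\[
Q'=g'(\Lambda)\Lambda'+O\bigl(\|[\Lambda,\Lambda']\|\bigr)=-k(\Lambda)\Lambda'k(\Lambda)+O\bigl(\|[\Lambda,\Lambda']\|\bigr),
\]
where the implied constants depend only on $g$ and $k$. The main term is nonnegative.

Moreover, $[\Lambda,\Lambda']=-\Gamma'w^{-2}[H_0,\widetilde A]$. The absolute row sums of $[H_0,\widetilde A]$ are at most $\sum_v(1+U\deg v)\le(1+2Ud)n$ if $U<\infty$, and at most $n$ if $U=\infty$. Since $w$ is proportional to $n$, there is a constant $C'$ such that
\begin{equation}\label{deriv}
Q'(t)\ge-C'|\Gamma'(t)|/n .
\end{equation}

Inserting \eqref{comm} and \eqref{deriv} into \eqref{qprime} and integrating, we obtain
\[
\|1_{\cV}\psi(T)\|^2\ge q(T)\ge q(0)-2nT\,2^{-\zeta an}-2C'\Gamma_*/n .
\]
The theorem follows with $c=\zeta a/2$.
\end{proof}

\end{document}
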